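\documentclass[10pt,journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Gyroscopic Forces and Lyapunov Stabilization\\ of Mechanical Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Kelvin's theorem, gyroscopic forces cannot stabilize a nondegenerate equilibrium whose degree of instability is odd. The converse is classical for linear systems. It is proved here for nonlinear systems, in the sense of Lyapunov, with any number of degrees of freedom and without symmetry. The kinetic and potential energies are left unchanged, and the stabilizing force is that of a static magnetic field of any prescribed finite smoothness. Every saddle of even index is covered. The only case left open is a maximum, in even dimension at least four, at which the Hessian of the potential is proportional to the inertia matrix. The field is designed so that a sequence of hypersurfaces filled with quasi-periodic motions blocks Arnold diffusion. The theory is applied to a charge in an electrostatic field and to the inverted multiple pendulum.
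\end{abstract}

\section{Introduction}
The theory of gyroscopic stabilization goes back to Thomson and Tait \cite{TT} and was put on a rigorous basis by Chetaev \cite{Ch}. One is given a mechanical system at a nondegenerate critical point of its potential and asks whether the equilibrium can be made stable by adding to the Lagrangian a term linear in the velocities. Such a term models hidden rotors or a magnetic field, and it does not change the energy. If the Morse index of the critical point, called the \emph{degree of instability}, is odd, the answer is negative. Nonlinear and degenerate versions of this theorem were studied by Bolotin and Negrini \cite{BN}, Sosnitskii \cite{So}, and Kozlov \cite{Ko2}. If the degree is even, the linearized equations can always be stabilized; see Kozlov \cite{Ko1} for criteria and for the case of a charged particle.

Linear stability does not decide the nonlinear problem, because the spectrum is imaginary and the energy is indefinite. With two degrees of freedom the gap is closed by KAM theory, since invariant tori divide the energy levels \cite{AKN,Ha}. With three or more they do not. Normal forms then give stability for very long times \cite{BFN}, but Arnold conjectured that a generic indefinite elliptic equilibrium is unstable. Douady \cite{Do} showed that instability is dense among smooth Hamiltonians with such an equilibrium, and analytic results were obtained by Fayad \cite{Fa} and by Fayad, Paradela, Saprykina, and Seara \cite{FPSS}. In these dimensions, the proofs of gyroscopic stabilization for all time that are known to us rely on additional first integrals, which a general system does not possess.

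The purpose of this paper is to show that an even degree of instability is nevertheless sufficient. We prove that \emph{a nondegenerate equilibrium of a smooth mechanical system can be made Lyapunov stable by a term linear in the velocities if and only if its degree of instability is even} (Theorem~\ref{main.thm}). One degenerate family is excepted: maxima in even dimension $n\ge4$ at which all eigenvalues of the Hessian, relative to the inertia matrix, coincide. In particular, the answer is complete for all saddles and for all systems with three, or any odd number of, degrees of freedom. The added term can be taken of class $C^s$ for any finite $s$.

As in the method of controlled Lagrangians \cite{BLM}, the control is found by matching the controlled system with a stable one, here a system of harmonic oscillators. This is comparatively easy if the added term may be any function on phase space; see Vittot, Chandre, Ciraolo, and Lima \cite{VCCL} and Treschev \cite{Tr2}. A vector potential, however, depends on the position alone. We therefore require exact matching only along a sphere made up of invariant tori. The obstruction is the average of the error over these tori, and removing it amounts to inverting a Radon transform. The main observation is that, for a suitable constant field, the projections of the tori to configuration space touch a common hyperplane at distinct points and with nonzero velocity. A potential concentrated near that hyperplane acts on the tori separately.

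Several ingredients have precedents. Counterterms and iteration with approximate solutions are due to Moser \cite{Mo1,Mo2}. Treschev \cite{Tr1} used a function of position, the boundary of a billiard, to remove all Birkhoff invariants formally. A Nash--Moser scheme was combined with a Radon transform by Guillemin \cite{Gu} and, for magnetic systems on the two-torus, by Asselle, Benedetti, and Berti \cite{ABB}. Nested magnetic barriers, each effective for small energy, were used by Enciso and Peralta-Salas \cite{EP} to stabilize a charge at rest in $\R^3$ in the absence of a potential. Their barriers come from rotational symmetry, which is not available here.

Section~\ref{overview.sec} recalls the classical theory. Matching to first order and to any finite order is carried out in Section~\ref{formal.sec}, and exact matching on a sphere in Section~\ref{exact.sec}. Stability is proved in Section~\ref{stability.sec}, and Section~\ref{examples.sec} contains the examples.

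\section{An Overview of Gyroscopic Stabilization}\label{overview.sec}
Consider, near the origin of $\R^n$, the Lagrangian
\begin{equation}\label{lagr.eqn}
L_A(q,\dot q)=\tfrac12\, g(q)\dot q\cdot\dot q+A(q)\cdot\dot q-V(q).
\end{equation}
The positive-definite matrix $g$ and the potential $V$ are given and of class $C^\infty$, with $V(0)=0$ and $dV(0)=0$. The one-form $A$ is to be chosen. The Hamiltonian is
\[
H_A(q,p)=\tfrac12\, g(q)^{-1}\big(p-A(q)\big)\cdot\big(p-A(q)\big)+V(q).
\]
We assume that $K=D^2V(0)$ is invertible and use linear coordinates in which $g(0)=I$ and $K=\operatorname{diag}(k_1,\dots,k_n)$. The degree of instability is the number of negative $k_j$. The origin is called an \emph{umbilic maximum} if $k_1=\dots=k_n<0$.

The linearized equations are
\begin{equation}\label{linear.eqn}
\ddot q=G\dot q-Kq,\qquad G=DA(0)^T-DA(0),
\end{equation}
and their characteristic polynomial is the determinant of $P(\lambda)=\lambda^2-\lambda G+K$. If the degree of instability is odd, then $\det P(0)<0$, so there is a positive root. The equilibrium is then unstable for every $A$ of class $C^2$, which is Kelvin's theorem. If the degree is zero, the energy is a Lyapunov function for $A=0$.

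In Sections~\ref{formal.sec} and \ref{exact.sec} we assume that the degree of instability is even and positive and that $K$ is not a multiple of the identity.

\section{Matching to Finite Order}\label{formal.sec}
\subsection{The Constant Field}
For a skew-symmetric matrix $G$, let $H_2$ be the quadratic part of $H_A$ with $A=-\frac12Gq$. Points of $\C^n$ are written as $z=u+iw$, where $(u,w)$ are canonical coordinates.

\begin{theorem}\label{linear.thm}
There are a skew-symmetric $G$, a linear symplectic map $\Phi_0:z\mapsto(q,p)$, and $\ell\in\R^n$ with the following properties.
\begin{enumerate}
\item[(a)] $H_2\circ\Phi_0=h:=\frac12\sum\omega_j|z_j|^2$, where $\omega$ has entries of both signs and $|k\cdot\omega|\ge C^{-1}|k|^{-n}$ for $k\in\mathbb Z^n\setminus\{0\}$.
\item[(b)] The $q$-component of $\Phi_0$ is $Q_0(z)=\sum(u_ja_j+w_jb_j)$, where $a_1,\dots,a_n$ is a basis of $\R^n$, $\ell\cdot a_j=c_j>0$, and $\ell\cdot b_j=0$.
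\item[(c)] The vectors $b_1,\dots,b_n$ have rank $n-1$, and $\sum c_jb_j=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x(t)$ solve \eqref{linear.eqn} with $x(0)=0$ and $\dot x(0)=\ell$. Let $\mathcal P$ be the affine space, of dimension $n-1$, of even monic polynomials of degree $2n$ with constant term $\det K$. Consider three conditions on $(G,\ell)$:
\begin{enumerate}
\item[(i)] the odd parts of the components of $x$ are linearly independent functions;
\item[(ii)] their even parts span a space of dimension at least $n-1$;
\item[(iii)] the map $G\mapsto\det P\in\mathcal P$ is a submersion at $G$.
\end{enumerate}
Each condition fails on an algebraic set. We show by induction on $n$ that these sets are proper, whatever the signs of the $k_j$. Order the coordinates so that $k_1\ne k_2$. The case $n=1$ is immediate. For $n\ge2$ write
\[
K=\begin{pmatrix}K'&0\\0&k_n\end{pmatrix},\qquad
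G=\begin{pmatrix}G'&\varepsilon y\\-\varepsilon y^T&0\end{pmatrix},\qquad \lambda_0^2=-k_n,
\]
and mark the objects of the smaller system by primes.

The diagonal matrix $K'-k_n$ is nonzero. Hence $P'(\lambda_0)=K'-k_n-\lambda_0G'$ is invertible for generic $G'$: it suffices to take large $2\times2$ blocks in $G'$, leaving one nonzero diagonal entry unpaired if $n-1$ is odd. The matrix
\[
T=P'(\lambda_0)^{-1}+P'(-\lambda_0)^{-1}=2P'(\lambda_0)^{-1}(K'-k_n)P'(-\lambda_0)^{-1}
\]
is then real, symmetric, and nonzero. Choose $(G',\ell')$ satisfying (i)--(iii), and $y$, so that $y\cdot T\ell'\ne0$ and $y\cdot Ty\neq0$. The exponentials $e^{\pm\lambda_0t}$ do not occur in solutions of the smaller system.

For $\varepsilon=0$ and $\ell=(\ell',1)$ we have $x_n=\lambda_0^{-1}\sinh\lambda_0t$, which gives (i).

For $\ell=(\ell',0)$ and $\varepsilon\to0$, the first $n-1$ components of $x$ tend to the solution of the smaller system, and $x_n/\varepsilon$ tends to the function with Laplace transform
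\[
-\frac{\lambda\; y\cdot P'(\lambda)^{-1}\ell'}{\lambda^2+k_n}.
\]
The even part of this function contains $\cosh\lambda_0t$ with coefficient $-\frac12y\cdot T\ell'\neq0$. This gives (ii) for small $\varepsilon\ne0$.

Finally,
\[
\det P(\lambda)=\det P'(\lambda)\,\big(\lambda^2+k_n+\varepsilon^2\lambda^2\,y\cdot P'(\lambda)^{-1}y\big).
\]
At $\varepsilon=0$ the derivatives with respect to $G'$ span a space of dimension $n-2$ of polynomials vanishing at $\lambda_0$. The derivative with respect to $\varepsilon^2$ does not vanish at $\lambda_0$. This gives (iii) for small $\varepsilon\ne0$ and completes the induction.

Now pair the negative $k_j$ and couple each pair by a large entry $G_{ij}$. The frequencies of a pair satisfy $(\omega^2-k_i)(\omega^2-k_j)=G_{ij}^2\omega^2$, so one is large and the other is small. We can make these frequencies distinct from each other and from the numbers $\sqrt{k_j}$ with $k_j>0$. The spectrum is then imaginary, and $H_2$ is definite on the real invariant subspace of each pair of eigenvalues. By Krein's theorem \cite{YS}, these two properties persist under small perturbations. Thus the spectrum is imaginary on an open set of matrices $G$, and (i)--(iii) hold on a smaller open set of pairs $(G,\ell)$.

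By (iii), the corresponding vectors $(|\omega_j|)$ fill an open part of the hypersurface $\prod\omega_j^2=\det K$. The Diophantine condition in (a) holds almost everywhere in $\R^n$ and is invariant under dilations and changes of sign. We may therefore choose $G$ so that it holds. The frequencies are then distinct, so $H_2$ has the normal form $h$. Both signs occur because $H_2$ is indefinite.

Rotate each $z_j$ so that $\ell\cdot Q_0=\sum c_ju_j$ with $c_j\ge0$. The vector $(q,p)=(0,\ell)$ is the Hamiltonian vector field of $-\ell\cdot q$, so it corresponds to $z=ic$. The flow of $h$ is $z_j\mapsto e^{-i\omega_jt}z_j$, and hence
\[
x(t)=\sum c_j(a_j\sin\omega_jt+b_j\cos\omega_jt).
\]
Condition (i) now gives (b). Condition (ii) and $x(0)=0$ give (c).
\end{proof}

These data are fixed from now on. The velocity $\dot q$ of the linear system is
\[
v_0(z)=\sum\omega_j(w_ja_j-u_jb_j).
\]
Let $\Delta=\{\rho\in\R^n:\rho_j\ge0,\ c\cdot\rho=1\}$, regarded also as a subset of $\C^n$. Then
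\begin{equation}\label{velocity.eqn}
v_0(\rho)\ne0\quad\text{for all }\rho\in\Delta.
\end{equation}
Indeed, by (c), $v_0(\rho)=0$ would make $(\omega_j\rho_j)$ proportional to $c$. Since $\omega$ has entries of both signs, this forces $\rho=0$.

\subsection{Higher-Order Terms}
For a function $U$ on $\C^n$, let $\av U$ be its average under the rotations $z_j\mapsto e^{i\theta_j}z_j$. Dividing the Fourier components of $U$ by the numbers $ik\cdot\omega$ solves the homological equation
\begin{equation}\label{homological.eqn}
\{h,\chi\}=\av U-U,\qquad \|\chi\|_j\le C_j\|U\|_{j+2n+1},
\end{equation}
where $\|\cdot\|_j$ is the $C^j$ norm on a ball about the origin. If $U$ is a homogeneous polynomial, so is $\chi$. If $U$ vanishes on an open set invariant under the rotations, so does $\chi$.

\begin{theorem}\label{formal.thm}
For every $M$ there are a polynomial one-form $A^0=-\frac12Gq+O(|q|^3)$, a polynomial $F(t)=t+O(t^2)$, and a smooth local symplectic map $\Phi=\Phi_0+O(|z|^2)$ such that
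\[
F\circ H_{A^0}\circ\Phi=h+O(|z|^{M+2}).
\]
\end{theorem}

\begin{proof}
We remove the terms of degree $3,4,\dots$ in turn. A term with zero average is removed by the time-one map of the solution of \eqref{homological.eqn}, and terms of odd degree have zero average. In degree $2k\ge4$, add to $A^0$ a homogeneous one-form $f$ of degree $2k-1$, and add to $F$ a multiple of $t^k$. This leaves the lower degrees unchanged and alters the term of degree $2k$ by $-f(Q_0)\cdot v_0$ plus a multiple of $h^k$. It thus suffices to show that $h^k$ and the averages $\av{f(Q_0)\cdot v_0}$ span the homogeneous polynomials of degree $k$ in $I_j=|z_j|^2/2$.

Let $\Lambda$ be a linear functional on these polynomials that annihilates $h^k$ and all the averages. Put
\[
W(\gamma)=\Lambda\av{(\gamma\cdot u)^{2k}}=\frac{(2k)!}{2^k}\sum_{|\mu|=k}\frac{\gamma^{2\mu}}{\mu!^2}\,\Lambda(I^\mu).
\]
For $f=(\ell\cdot q)^{2k-1}\xi$ with $\xi\in\R^n$, the terms of $v_0$ containing $w_j$ average to zero, and we obtain $\sum\omega_j\,\partial_jW(c)\,b_j=0$. By Theorem~\ref{linear.thm}(c), the vector $(\omega_j\partial_jW(c))$ is proportional to $c$.

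The same argument applies to every covector near $\ell$, after a small rotation of the $z_j$. The resulting vectors $c$ fill an open set, because the differentials of the $c_j$ with respect to $\ell$ are the $a_j$. On that set $dW$ is proportional to the differential of $\sum\gamma_j^2/\omega_j$. By Euler's identity, $W$ is a constant multiple of $(\sum\gamma_j^2/\omega_j)^k$. Comparing coefficients gives $\Lambda(I^\mu)=t_0\,\mu!\,\omega^{-\mu}$ for some $t_0$. Then
\[
0=\Lambda(h^k)=t_0\,k!\;\#\{\mu:|\mu|=k\},
\]
and so $\Lambda=0$.
\end{proof}

\noindent\emph{Remark.} Replacing $H_A$ by $F\circ H_A$ only changes the unit of time on each energy level. It does not affect the orbits near the origin.

\section{Exact Matching on a Sphere}\label{exact.sec}
\subsection{The Matching Problem}
The set
\[
N=\Big\{z\in\C^n:\ \sum c_j|z_j|=1\Big\}
\]
is a topological sphere. It is the union of the tori $|z_j|=\rho_j$ with $\rho\in\Delta$. The image under $Q_0$ of such a torus touches the hyperplane $\ell\cdot q=1$ only at the point $Q_0(\rho)$, and these points are distinct.

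Fix a ball $\mathbb B$ about the origin with $N$ in its interior, and a compact neighborhood $\Omega$ of $Q_0(\Delta)$ with $0\notin\Omega$. For small $r>0$ and a one-form $\alpha$, put
\[
\mathcal H_\alpha(q,p)=r^{-2}F\big(H_{A^0}(rq,\,r(p-\alpha(q)))\big),\qquad \Phi_r(z)=r^{-1}\Phi(rz).
\]
This is the rescaled Hamiltonian for the vector potential $A^0(q)+r\alpha(q/r)$. As $r\to0$ we have, on bounded sets and in every $C^j$ norm,
\begin{equation}\label{scaled.eqn}
\mathcal H_0\to H_2,\qquad \Phi_r\to\Phi_0,\qquad \mathcal H_0\circ\Phi_r-h=O(r^M).
\end{equation}

A pair $(\alpha,\Psi)$ of class $C^j$ is called \emph{$j$-admissible} if $\alpha$ is supported in $\Omega$, the map $\Psi$ is a symplectic diffeomorphism of $\C^n$ equal to the identity outside $\mathbb B$, and $\|\alpha\|_j+\|\Psi-\id\|_j\le r^j$. Its \emph{error}, position, and velocity are the functions on $\mathbb B$ given by
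\[
E=\mathcal H_\alpha\circ\Phi_r\circ\Psi-h,\qquad Q=q\circ\Phi_r\circ\Psi,\qquad v=(\partial_p\mathcal H_\alpha)\circ\Phi_r\circ\Psi .
\]
We seek a pair whose error vanishes on $N$ together with its derivatives up to a given order. To first order, adding $f$ to $\alpha$ changes $E$ by $-f(Q)\cdot v$. In view of \eqref{homological.eqn}, the task is to prescribe $\av{f(Q)\cdot v}$ along $N$.

Below, $C$ and $C_j$ denote positive constants that may change from line to line. They do not depend on $r$, on the parameters $\delta,\lambda,\tau$ introduced later, or on the step of the iteration.

\subsection{Phase Functions}
Only the values of $Q$ near $N$ matter in the next two theorems. We therefore multiply $Q-Q_0$ by a fixed cutoff and regard $Q$ as defined on $\C^n$ and equal to $Q_0$ outside $\mathbb B$. Gradients on $\C^n$ are written as elements of $\C^n$.

\begin{theorem}\label{phase.thm}
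Let $L\ge3$. If $Q$ is sufficiently close to $Q_0$ in $C^L$ and $\gamma\in\R^n$ is sufficiently close to $c$, there is a map $\vartheta:\R^n\to\R^n$, small in $C^{L-1}$, with the following properties. Put $Z_\gamma(\rho)=(\rho_je^{i\vartheta_j(\rho)})$. Then $Q\circ Z_\gamma$ is a diffeomorphism of $\R^n$, and its inverse $Y_\gamma$ has uniformly bounded derivatives of orders $1$ to $L-1$. The functions $\psi_\gamma=\gamma\cdot Y_\gamma$ and $D_\gamma=\psi_\gamma\circ Q$ satisfy
\begin{equation}\label{touch.eqn}
D_\gamma(Z_\gamma(\rho))=\gamma\cdot\rho,\qquad \nabla D_\gamma(Z_\gamma(\rho))=(\gamma_je^{i\vartheta_j(\rho)}).
\end{equation}
Moreover, if $z\in N$ and $\rho_j=|z_j|$, then
\begin{equation}\label{convex.eqn}
\gamma\cdot\rho-D_\gamma(z)\ge C^{-1}|z-Z_\gamma(\rho)|^2 .
\end{equation}
\end{theorem}

\begin{proof}
For given $\rho$, consider the equations
\[
DQ\big((\rho_je^{i\vartheta_j})\big)^T\xi=(\gamma_je^{i\vartheta_j})
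\]
in the unknowns $(\xi,\vartheta)\in\R^{2n}$. For $Q=Q_0$ and $\gamma=c$ they do not involve $\rho$ and have the solution $(\ell,0)$. Their linearization there is
\[
(\xi',\vartheta')\mapsto\big(\xi'\cdot a_j+i(\xi'\cdot b_j-c_j\vartheta_j')\big),
\]
which is invertible by Theorem~\ref{linear.thm}(b). The implicit function theorem gives a solution $(\xi,\vartheta)(\rho)$ that is $C^{L-1}$-close to $(\ell,0)$ and constant for large $\rho$. The derivative of $Q\circ Z_\gamma$ is uniformly close to the matrix with columns $a_j$, so this map is a diffeomorphism with the stated bounds.

The equations give $\xi\cdot d(Q\circ Z_\gamma)=\gamma\cdot d\rho$. Hence $\nabla\psi_\gamma=\xi\circ Y_\gamma$, which proves \eqref{touch.eqn} and shows that the Hessian of $D_\gamma$ is uniformly small. For $z$ on the torus with radii $\rho$ and $Z=Z_\gamma(\rho)$, we have
\[
-\nabla D_\gamma(Z)\cdot(z-Z)=\sum_{\rho_j>0}\frac{\gamma_j}{2\rho_j}|z_j-Z_j|^2 .
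\]
The $\rho_j$ are bounded, and $z_j=Z_j$ when $\rho_j=0$. Taylor's formula now gives \eqref{convex.eqn}.
\end{proof}

\subsection{The Averaged Equation}
The sphere $N$ is singular where some $z_j$ vanishes, and we treat it one stratum at a time. Fix a nonempty $S\subset\{1,\dots,n\}$ and put
\[
N_S=\{z\in N: z_j=0\text{ for }j\notin S\},\qquad d_S(z)=\min_{j\in S}|z_j|.
\]
Let $\Pi=\{y\in\R^S:c\cdot y=1\}\subset\R^n$. Near the part of $N_S$ where $d_S>0$ we use coordinates $(y,\theta,x)$, with $y\in\Pi\cap\Delta$, defined by
\[
z_j=(1+\eta)y_je^{i\theta_j}\quad(j\in S),\qquad x=\big(\eta,(z_j,\bar z_j)_{j\notin S}\big).
\]
Fix an integer $\kappa$. For a function $U$ and a multi-index $\mu$ with $|\mu|\le\kappa$, write
\[
U_\mu(y,\theta)=\partial_x^\mu U\big|_{x=0},\qquad |U|_\lambda=\max_{|\mu|\le\kappa}\lambda^{-|\mu|}\sup|U_\mu| .
\]
Since $z$ is a smooth function of $(y,\theta,x)$ up to the boundary, $|U|_\lambda\le C\max_{j\le\kappa}\lambda^{-j}\|U\|_j$ for $\lambda\ge1$.

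Call $\mu$ \emph{balanced} if $\partial_x^\mu=\partial_\eta^{\mu_0}\prod_{j\notin S}(\partial_{z_j}\partial_{\bar z_j})^{\mu_j}$. For balanced $\mu$, the function $\av U_\mu$ is the mean of $U_\mu$ over $\theta$. For all other $\mu$ it is zero.

Let $\zeta_0$ be an even smooth function supported in $[-1,1]$ and equal to $1$ near $0$. Let $\zeta_1$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For a small parameter $\delta$ and a large parameter $\lambda$, put
\[
\zeta(y)=\prod_{j\in S}\zeta_1(y_j/\delta)\quad(y\in\Pi),\qquad \sigma=\lambda\delta^{-9}.
\]

\begin{theorem}\label{wave.thm}
For every $\kappa$ there are integers $L$, $C_1$ and a number $\delta_*>0$ with the following property. Suppose that
\[
\|Q-Q_0\|_L+\|v-v_0\|_L\le\delta_*,\qquad \delta\le\delta_*,\qquad \lambda\ge\delta^{-C_1}.
\]
Let $\mu^*$ be balanced, and let $\tau\in\R^S$ satisfy $\tau\cdot c=0$ and $|\tau|\le\lambda$. Then there is a smooth complex one-form $f$, supported in $\Omega$, such that
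\begin{enumerate}
\item[(a)] $\|f\|_j\le C_j\sigma^{j+n}$ for all $j\geq0$;
\item[(b)] $f$ vanishes within distance $\delta^8$ of $Q(N\cap\{d_S\le\delta/2\})$;
\item[(c)] the function $\sigma^{-|\mu|}\av{f(Q)\cdot v}_\mu$ differs by at most $\lambda^{-n-2}$ from $\zeta(y)e^{i\tau\cdot y}$ if $\mu=\mu^*$, and from $0$ for every other $\mu$ with $|\mu|\le\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\gamma$ range over the finite set given by
\[
\gamma_j=tc_j+\tau_j/\sigma\ \ (j\in S),\qquad t=1+l_0\delta^9,\qquad \gamma_j=(c_j^2+l_j\delta^9)^{1/2}\ \ (j\notin S),
\]
where $l_0,l_j\in\{0,\dots,\kappa\}$. Then $|\gamma-c|\le C\delta^9$. Let $\pi$ be the orthogonal projection of $\R^n$ onto $\Pi$. We first look for $f$ in the form $\sum_\gamma f_\gamma$, where
\begin{equation}\label{ansatz.eqn}
f_\gamma=e^{i\sigma\psi_\gamma}\,\beta_\gamma(\pi Y_\gamma)\,\zeta_0\big(\delta^{-8}|Y_\gamma-\pi Y_\gamma|\big)\,\frac{v}{|v|^2}\circ Z_\gamma\circ Y_\gamma
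\end{equation}
and the functions $\beta_\gamma$ on $\Pi$ are supported in $\operatorname{supp}\zeta$. These forms are supported in the interior of $\Omega$, and they are well defined by \eqref{velocity.eqn}.

\emph{Supports.} Suppose that $z\in N$ has radii $\rho$ and that $Q(z)$ is within $2\delta^8$ of $\operatorname{supp}f_\gamma$. Then $Y_\gamma(Q(z))$ is within $C\delta^8$ of $\operatorname{supp}\zeta$, so $D_\gamma(z)=1+O(\delta^8)$. Also $\gamma\cdot\rho=1+O(\delta^9)$. By \eqref{convex.eqn},
\begin{equation}\label{support.eqn}
0\le\gamma\cdot\rho-D_\gamma(z)\le C\delta^8,\qquad |z-Z_\gamma(\rho)|\le C\delta^4 .
\end{equation}
Hence $\rho=Y_\gamma(Q(Z_\gamma(\rho)))$ is within $C\delta^4$ of $\operatorname{supp}\zeta$, and $d_S(z)>\delta/2$. This proves (b) with $2\delta^8$ in place of $\delta^8$. It also shows that (c) needs to be checked only where $d_S(y)>\delta/2$.

\emph{Stationary phase.} Fix such a $y$, and let $\varphi(\theta)$ be the value of $D_\gamma$ at $(y,\theta,0)$. Write $f_\gamma(Q)\cdot v=e^{i\sigma D_\gamma}B$. By Leibniz' rule,
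\[
\sigma^{-|\mu|}\big(f_\gamma(Q)\cdot v\big)_\mu=e^{i\sigma\varphi}\sum_{l=0}^{|\mu|}\sigma^{-l}B^{(l)},\qquad B^{(0)}=B\,(i\partial_xD_\gamma)^\mu\big|_{x=0},
\]
where $B^{(l)}$ is linear in the derivatives of $B$ of order at most $l$.

By Theorem~\ref{phase.thm}, $\varphi$ attains its maximum $\gamma\cdot y=t+\tau\cdot y/\sigma$ at $\theta^*=(\vartheta_j(y))_{j\in S}$, and $-\varphi''(\theta^*)\ge C^{-1}\delta^2$. By \eqref{support.eqn}, the amplitudes are supported where $|\theta-\theta^*|\le C\delta^3$ and $\varphi(\theta^*)-\varphi\le C\delta^8$. Substitute
\[
\theta=\theta^*+\delta^4\big(-\varphi''(\theta^*)\big)^{-1/2}\theta'.
\]
The amplitudes are now supported in a fixed ball. On any fixed ball,
\[
\delta^{-8}\big(\varphi-\varphi(\theta^*)\big)=-\tfrac12|\theta'|^2+O(\delta)\quad\text{in }C^{L-1}.
\]

We apply the stationary phase theorem \cite[Theorem 7.7.5]{Ho} with the large parameter $\sigma\delta^8$. It gives an expansion with $J$ terms whose remainder is at most $C(\sigma\delta^8)^{-J}$ times the $C^{2J}$ norm of the amplitude. The constant is uniform for phases that are $C^{3J+1}$-close to a fixed nondegenerate quadratic form. The $l$th term is a differential operator of order $2l$ applied to the amplitude at the critical point. Apart from the usual determinant factor, its coefficients are polynomials in the derivatives of the phase and in the inverse of its Hessian.

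Take $J=2n+3$, sum over $\gamma$, and write $\beta=(\beta_\gamma)$. For balanced $\mu$ we obtain
\begin{equation}\label{expansion.eqn}
\sigma^{-|\mu|}\av{f(Q)\cdot v}_\mu=\sigma^{-|S|/2}e^{i\tau\cdot y}\sum_{l<J}\sigma^{-l}(\mathcal L_l\beta)_\mu(y)+O\big(\sigma^{-J}\delta^{-C}\|\beta\|_{2J+\kappa}\big).
\end{equation}
Here $\mathcal L_l$ is a matrix of differential operators on $\Pi$ of order at most $2l+\kappa$. If $L$ is large enough, the coefficients and any prescribed number of their derivatives are bounded by $\delta^{-C}$ on $\{d_S>\delta/2\}$.

\emph{The leading matrix.} By \eqref{touch.eqn}, at the critical point we have
\[
B=\beta_\gamma(y),\qquad \partial_\eta D_\gamma=\gamma\cdot y,\qquad \partial_{z_j}D_\gamma\,\partial_{\bar z_j}D_\gamma=\gamma_j^2/4\quad(j\notin S).
\]
Thus $\mathcal L_0$ is multiplication by the matrix
\[
(\mathcal L_0)_{\mu\gamma}=m_\gamma(y)\,\big(i(t+\tau\cdot y/\sigma)\big)^{\mu_0}\prod_{j\notin S}\big(-\gamma_j^2/4\big)^{\mu_j},
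\]
where $|m_\gamma|=(2\pi)^{-|S|/2}|\det\varphi''(\theta^*)|^{-1/2}\ge C^{-1}$. Up to the factors $m_\gamma$, its rows are distinct rows of a tensor product of Vandermonde matrices whose nodes are at least $C^{-1}\delta^9$ apart. It therefore has a right inverse $\mathcal R(y)$ obeying bounds of the same form $\delta^{-C}$.

Let $\mathbf e$ be the coordinate vector with index $\mu^*$, and put
\[
\beta^{0}=\zeta\,\mathcal R\mathbf e,\qquad \beta^{l}=-\mathcal R\sum_{j=1}^{l}\mathcal L_j\beta^{l-j},\qquad \beta=\sigma^{|S|/2}\sum_{l<J}\sigma^{-l}\beta^{l}.
\]
These functions are supported in $\operatorname{supp}\zeta$. Let $L'=\kappa+2n+4$. Choose $L$, and then $C_1$, large enough. By \eqref{expansion.eqn}, (c) holds with an error at most $C\sigma^{-n-3}$, and the factor multiplying $e^{i\sigma\psi_\gamma}$ in \eqref{ansatz.eqn} has $C^{L'}$ norm at most $\sigma^n$.

\emph{Smoothing.} Finally, mollify this factor and the phase $\psi_\gamma$ at the scale $1/\sigma$. Use a kernel supported in the unit ball whose moments of orders $1$ to $L'$ vanish. The resulting form is smooth and satisfies (a) for all $j$. Its support has grown by at most $1/\sigma\le\delta^8$, so (b) holds. For $j\le\kappa$ it has changed by at most $C\sigma^{j+n+1-L'}\le C\sigma^{j-n-3}$ in $C^j$, so (c) holds as well.
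\end{proof}

\noindent\emph{Remark.} The exponent $n$ in (a) does not depend on $\kappa$. In addition, $\sigma$ exceeds $\lambda$ only by a small power of $\lambda$ when $\delta^{-1}$ is a small power of $\lambda$. The iteration uses both facts.

\subsection{The Iteration}
We say that a function \emph{vanishes to order $j$} on a set if it vanishes there with all its derivatives of order at most $j$.

\begin{theorem}\label{stratum.thm}
For every $s\ge2$ there is $M\ge s$ such that the following holds whenever \eqref{scaled.eqn} is valid with this $M$ and $r$ is small enough. Let $(\alpha_0,\Psi_0)$ be an $M$-admissible pair whose error $E_0$ vanishes to order $M$ on $N_S\cap\{d_S=0\}$. Then there is an $s$-admissible pair whose error $E$ vanishes to order $s$ on $N_S$, while $E-E_0$ vanishes to order $s$ on $N\cap\{d_S=0\}$.
\end{theorem}

\begin{proof}
\emph{Parameters.} Put $n_0=4n+2$ and $\kappa=\max(s,2n_0+3)$. Take $L$ and $C_1$ from Theorem~\ref{wave.thm}, with $L\ge\kappa+2n+4$ and $C_1\ge9\kappa$. Set
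\[
s_1=L+2,\qquad m=4(s_1+n_0),\qquad \nu=(C_1+12m)^{-1},
\]
and choose an integer $M$ with $\nu M\ge\kappa+m+3$. Define
\[
\lambda_0=1/r,\qquad \lambda_{k+1}=\lambda_k^{1+1/m},\qquad \delta_k=\lambda_k^{-\nu},\qquad \sigma_k=\lambda_k\delta_k^{-9}.
\]
For small $r$ these numbers satisfy
\begin{equation}\label{parameters.eqn}
\delta_k^{-9\kappa}\le\delta_k^{-C_1}\le\lambda_k,\qquad \sigma_k\le\lambda_k^2,\qquad \sigma_k\le\lambda_{k+1}^{1-3\nu},\qquad 4\delta_{k+1}\le\delta_k .
\end{equation}

We construct pairs $(\alpha_k,\Psi_k)$ of class $C^M$, with errors $E_k$, such that
\begin{enumerate}
\item[(1)] $(\alpha_k,\Psi_k)$ is $s_1$-admissible;
\item[(2)] $\|\alpha_k\|_M+\|\Psi_k-\id\|_M\le\lambda_k^{(1-2\nu)M}$;
\item[(3)] $|E_k|_{\lambda_k}\le\lambda_k^{-m}$;
\item[(4)] $E_k=E_0$ near $N\cap\{d_S\le2\delta_k\}$.
\end{enumerate}
They hold for $k=0$ by \eqref{scaled.eqn}. Assume that they hold up to step $k$, and drop the index $k$.

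We use the standard estimate $\|U\circ\Theta\|_M\le C(\|U\|_M+\|U\|_1\|D\Theta\|_{M-1})$, valid when $D\Theta$ is bounded. Together with (1) and (2), it gives
\[
\|E\|_{s_1}\le C,\qquad \|E\|_M\le C\lambda^{(1-2\nu)M}.
\]
By (1) and \eqref{scaled.eqn}, Theorem~\ref{wave.thm} applies to $Q$ and $v$.

\emph{Smoothing the error.} Regard $\zeta E_\mu$ as a periodic function of $(y,\theta)$, using a fixed large cube in $\Pi$. Let $\mathcal S$ multiply the Fourier coefficient of frequency $\xi$ by $\zeta_0(|\xi|/\lambda)$. Define the real function
\[
\hat E=\zeta(y)\,\zeta_0(\lambda|x|)\sum_{|\mu|\le\kappa}\frac{x^\mu}{\mu!}\,\mathcal S(\zeta E_\mu).
\]
It is smooth and vanishes near $N\cap\{d_S\le\delta/2\}$. By (3),
\[
\|\hat E\|_j\le C_j(\lambda/\delta)^j\lambda^{-m}\le C_j\sigma^j\lambda^{-m}.
\]
Moreover,
\[
(E-\hat E)_\mu=(1-\zeta^2)E_\mu+\zeta\,(1-\mathcal S)(\zeta E_\mu).
\]
The first term is supported where $d_S\le2\delta$, hence within distance $C\delta$ of $N_S\cap\{d_S=0\}$. (It is absent if $|S|=1$.) By (4) and the hypothesis on $E_0$, it is at most $C\delta^{M-\kappa}$. The second term is at most $C(\lambda\delta)^{\kappa-M}\|E\|_M$. Both bounds are at most $C\lambda^{\kappa-\nu M}$, and so
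\begin{equation}\label{tail.eqn}
|E-\hat E|_\lambda\le C\lambda^{-m-3}.
\end{equation}

\emph{The correction.} For balanced $\mu$ we have
\[
\sigma^{-|\mu|}\av{\hat E}_\mu=\zeta(y)\sum_{|\tau|\le\lambda}\epsilon_{\mu\tau}e^{i\tau\cdot y},\qquad |\epsilon_{\mu\tau}|\le C\lambda^{-m},
\]
and the sum has at most $C\lambda^{n-1}$ terms. Let $f_{\mu\tau}$ be the forms given by Theorem~\ref{wave.thm}, and put $f=\operatorname{Re}\sum\epsilon_{\mu\tau}f_{\mu\tau}$. By \eqref{parameters.eqn},
\begin{equation}\label{average.eqn}
\|f\|_j\le C_j\sigma^{j+2n}\lambda^{-m},\qquad \big|\av{\hat E-f(Q)\cdot v}\big|_\lambda\le C\delta^{-9\kappa}\lambda^{-m-3}\le C\lambda^{-m-2}.
\end{equation}

Let $\tilde Q$ and $\tilde v$ be mollifications of $Q$ and $v$ at the scale $1/\sigma$, by a kernel with $L$ vanishing moments. Let $U$ be the product of $\hat E-f(\tilde Q)\cdot\tilde v$ and a fixed radial cutoff that is supported inside $\mathbb B$ and equals $1$ near $N$. Then $\|U\|_j\le C_j\sigma^{j+2n}\lambda^{-m}$ for all $j$. Near $N$ and for $j\le\kappa$, the function $U$ differs from $\hat E-f(Q)\cdot v$ by at most $C\sigma^{j+2n+1-L}\lambda^{-m}$ in $C^j$. Let $\chi$ solve \eqref{homological.eqn} for this $U$. Using \eqref{average.eqn}, we obtain
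\begin{gather}
\|f\|_j+\|\chi\|_{j+1}\le C_j\sigma^{j+n_0}\lambda^{-m}\quad\text{for all }j,\label{size.eqn}\\
\big|\hat E-f(Q)\cdot v+\{h,\chi\}\big|_\lambda\le C\lambda^{-m-2}.\label{residual.eqn}
\end{gather}

Let $\Theta$ be the time-one map of $\chi$, and put
\[
\alpha_{k+1}=\alpha+f,\qquad \Psi_{k+1}=\Psi\circ\Theta .
\]
By Theorem~\ref{wave.thm}(b), the functions $f(Q)$, $U$, and $\chi$ vanish near the invariant set $N\cap\{d_S\le\delta/2\}$. Hence $E_{k+1}=E$ near that set, and (4) holds at step $k+1$.

\emph{The new error.} By Taylor's formula,
\[
E_{k+1}=(E-\hat E)+\big(\hat E-f(Q)\cdot v+\{h,\chi\}\big)+\{E,\chi\}+R,
\]
where
\[
\|R\|_\kappa\le C\big(\|f\|_{\kappa+1}+\|\chi\|_{\kappa+2}\big)^2\le C\lambda^{4(\kappa+1+n_0)-2m}\le C\lambda^{-m-2}.
\]

It remains to estimate $\{E,\chi\}$ at a point $z\in N_S$ with $d_S(z)\ge\delta/2$. On the ball of radius $1/\lambda$ about $z$, Taylor's formula in $x$ and (3) give $|E|\le C\lambda^{-\kappa-1}$. Since $\|E\|_{\kappa+1}\le C$, interpolation on this ball gives $|D^jE(z)|\le C\lambda^{j-\kappa-1}$ for $j\le\kappa+1$. By \eqref{size.eqn} and \eqref{parameters.eqn},
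\[
|\{E,\chi\}|_\lambda\le C\lambda^{-\kappa}\delta^{-9\kappa}\sigma^{n_0}\lambda^{-m}\le C\lambda^{-\kappa+1+2n_0-m}\le C\lambda^{-m-2}.
\]
Combining this with \eqref{tail.eqn} and \eqref{residual.eqn}, we find
\[
|E_{k+1}|_{\lambda_{k+1}}\le|E_{k+1}|_\lambda\le C\lambda^{-m-2}\le\lambda^{-m-1}=\lambda_{k+1}^{-m},
\]
which is (3).

\emph{Norms and convergence.} The usual estimate for flows gives $\|\Theta-\id\|_j\le C_j\|\chi\|_{j+1}$, because $\|\chi\|_2\le1$. By \eqref{size.eqn}, the left side of (2) at step $k+1$ is therefore at most
\[
C\big(\lambda^{(1-2\nu)M}+\sigma^M\big)\le C\lambda_{k+1}^{(1-3\nu)M}\le\lambda_{k+1}^{(1-2\nu)M}.
\]
Next, $\|f\|_{s_1}+\|\Theta-\id\|_{s_1}\le C\lambda^{-s_1-1}$, and composition with $\Theta$ multiplies $C^{s_1}$ norms by at most $1+C\|\Theta-\id\|_{s_1}$. Summing over the steps gives
\[
\|\alpha_{k+1}\|_{s_1}+\|\Psi_{k+1}-\id\|_{s_1}\le r^M+C\sum_{l\le k}\lambda_l^{-s_1-1}\le Cr^{s_1+1}\le r^{s_1},
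\]
which is (1). This completes the induction.

The same bounds show that $(\alpha_k,\Psi_k)$ converges in $C^{s_1-1}$ to an $s$-admissible pair. By (3), its error satisfies $E_\mu=0$ for $|\mu|\le\kappa$. Thus $E$ vanishes to order $\kappa\ge s$ on $N_S\cap\{d_S>0\}$ and, by continuity, on $N_S$. The assertion about $E-E_0$ follows from (4).
\end{proof}

\section{Lyapunov Stability}\label{stability.sec}

\begin{theorem}\label{main.thm}
Let $g$ and $V$ be of class $C^\infty$, and let the origin be a nondegenerate critical point of $V$ that is not an umbilic maximum. Let $s\ge2$ be an integer. There is a one-form $A$ of class $C^s$ for which the equilibrium $q=\dot q=0$ of \eqref{lagr.eqn} is \textbf{Lyapunov stable} if and only if the degree of instability is even. In that case $A$ can be chosen so that every motion with sufficiently small initial data satisfies
\begin{equation}\label{bound.eqn}
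|q(t)|+|\dot q(t)|\le C\big(|q(0)|+|\dot q(0)|\big)\quad\text{for all }t\in\R .
\end{equation}
\end{theorem}

\begin{proof}
By Section~\ref{overview.sec}, we may assume that the degree is even and positive. Then $K$ is not a multiple of the identity.

\emph{One invariant sphere.} List the nonempty subsets of $\{1,\dots,n\}$ as $S_1,\dots,S_J$ in order of nondecreasing size. Put $M_J=s$, and let $M_{l-1}$ be the number that Theorem~\ref{stratum.thm} associates with $M_l$ and $S_l$. Apply Theorem~\ref{formal.thm} with $M=M_0$.

Starting from $(0,\id)$, apply Theorem~\ref{stratum.thm} to $S_1,\dots,S_J$ in turn. Its hypothesis holds at each stage, because $N_{S_l}\cap\{d_{S_l}=0\}$ is a union of earlier strata. The error continues to vanish to order $M_l$ on all earlier strata, because they lie in $\{d_{S_l}=0\}$. For every small $r$ we thus obtain an $s$-admissible pair $(\alpha_r,\Psi_r)$ whose error satisfies $E=0$ and $dE=0$ on $N$.

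The Hamiltonian vector fields of $h+E$ and $h$ are of class $C^1$ and agree on $N$. Hence $N$ is invariant under the flow of $h+E$. In the original variables, the sphere
\[
\Sigma_r=\Phi\big(r\Psi_r(N)\big)
\]
is invariant, in both directions of time, for the vector potential $A^0(q)+r\alpha_r(q/r)$. It bounds an open set $\mathcal D_r$ that contains the ball of radius $r/C$ about the origin and lies in the ball of radius $Cr$.

\emph{All scales at once.} For any vector potential with $|A(q)-A^0(q)|\le|q|$, the formula for $H_A$ gives, near the origin,
\[
|q|^2+|p|^2\le C\big(|H_A(q,p)|+|q|^2\big).
\]
There is therefore a constant $C_2>1$, independent of $r$ and of such $A$, with the following property. The annulus
\[
\mathcal A_r=\{q:\ r/C_2<|q|<C_2r\}
\]
contains $r\Omega$ and the position of every point of $\Sigma_r$ at which $|H_A|\le r^2/C_2$.

Put $r_i=r_0C_2^{-2i}$ with $r_0$ small, so that the annuli $\mathcal A_{r_i}$ are disjoint. Define
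\[
A(q)=A^0(q)+\sum_{i\ge0}r_i\,\alpha_{r_i}(q/r_i).
\]
The $i$th term has $C^s$ norm at most $r_i^{1-s}r_i^s=r_i$. Hence $A$ is of class $C^s$, and $|A(q)-A^0(q)|\le|q|$.

Consider a motion of $H_A$ that starts in $\mathcal D_{r_i}$ with $|H_A|\le r_i^2/C_2$. Suppose that it reaches $\Sigma_{r_i}$, and consider the first moment at which it does so. Its position at that moment lies in $\mathcal A_{r_i}$, where $A$ coincides with $A^0(q)+r_i\alpha_{r_i}(q/r_i)$. By invariance and uniqueness of solutions, the motion was already on $\Sigma_{r_i}$ slightly earlier, which is a contradiction. The same argument applies to negative time.

Thus, for a suitable constant $C_3$, every motion that starts within $r_i/C_3$ of the origin remains in $\mathcal D_{r_i}$ for all time. Taking the largest such $i$ gives \eqref{bound.eqn}.
\end{proof}

\noindent\emph{Remark.} An umbilic maximum in odd dimension cannot be stabilized, by Kelvin's theorem. For $n=2$ it can be, by the following classical argument. In complex notation, the solutions of \eqref{linear.eqn} for a suitable large $G$ are $q=Z_1e^{i\Omega_1t}+Z_2e^{i\Omega_2t}$, where $\Omega_1,\Omega_2>0$ have irrational ratio. The average of $|q|^2(q_1\dot q_2-q_2\dot q_1)$ is
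\[
\big(|Z_1|^2+|Z_2|^2\big)\big(\Omega_1|Z_1|^2+\Omega_2|Z_2|^2\big)+(\Omega_1+\Omega_2)|Z_1Z_2|^2,
\]
which is positive away from the origin. Add to $A$ a large multiple of $|q|^2(q_1dq_2-q_2dq_1)$. The quartic part of the Birkhoff normal form then vanishes nowhere on the null cone of the quadratic part, except at the origin. By the theorem of Arnold and Moser \cite{AKN}, a nonresonant equilibrium with two degrees of freedom and this property is stable. The exception in Theorem~\ref{main.thm} is therefore relevant only for even $n\ge4$.

\section{Stabilization of a Charge and of the Multiple Pendulum}\label{examples.sec}
A particle of unit mass and charge in static electric and magnetic fields obeys
\[
\ddot q=-\nabla V(q)+\dot q\times\operatorname{curl}A(q),\qquad q\in\R^3 .
\]
Away from the sources of the electric field, $V$ is harmonic. A nondegenerate equilibrium is then a saddle of index one or two, and reversing the sign of the charge interchanges the two cases. By Theorem~\ref{main.thm}, \emph{at every nondegenerate zero of an electrostatic field, charges of exactly one sign can be held in Lyapunov stable equilibrium by a static magnetic field}. For the ideal Penning trap this follows from the explicit solution. Here the electric field may be anharmonic and have no symmetry. The magnetic field depends on the ratio of charge to mass, and it is not required to be free of currents.

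Consider next a planar pendulum with $n\ge2$ links of lengths $l_j$ and point masses $m_j$ at their ends. Let $\phi_j$ be the angles from the upward vertical, and let $\bar m_j=m_j+\dots+m_n$. With unit gravity,
\[
g_{ij}=\bar m_{\max(i,j)}\,l_il_j\cos(\phi_i-\phi_j),\qquad V=\sum\bar m_jl_j(\cos\phi_j-1).
\]
At the upright position the Hessian of $V$ is diagonal and $g$ is not, so the maximum is not umbilic. Consequently, for all masses and lengths, the upright position can be made Lyapunov stable by a term $A(\phi)\cdot\dot\phi$ if and only if the number of links is even.

\section{Conclusions}
We have shown that the parity condition of Thomson and Tait is sufficient for gyroscopic stabilization in the sense of Lyapunov, in any dimension, apart from umbilic maxima with an even number $n\ge4$ of degrees of freedom. For those maxima the vectors $a_j$ of Theorem~\ref{linear.thm} are dependent for every $G$, and we do not know the answer. An arbitrarily small change of the inertia matrix removes the exception.

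The stabilizing field depends on the exact kinetic and potential energies, and stability is not claimed to survive perturbations of either. It also remains open whether the field can be chosen of class $C^\infty$, or analytic when the data are analytic.

\end{document}
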